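\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\SU}{\mathrm{SU}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The threshold for H\"older continuity]{The arithmetic threshold for H\"older continuity of absolutely continuous spectral measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spectral measures of the almost Mathieu operator with $0<|\lambda|<1$ are $1/2$-H\"older, uniformly in the phase, if and only if $\sum|\lambda|^{q_n}(q_{n+1}/q_n)^2<\infty$, where $q_n$ are the continued fraction denominators of the frequency. In that case $\mu(X)\le C|X|^{1/2}$ for every Borel set $X$. For a general analytic potential, this bound holds near each energy which is subcritical in a band $|\Im x|<h$ with $\pi h>\beta(\alpha)$. The constant $\pi$ is optimal, and beyond the threshold we find the optimal log-H\"older exponent of the integrated density of states.
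\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the operators $H_x=H_{v,\alpha,x}$ on $\ell^2(\Z)$ given by
\[
(H_xu)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n,
\]
with $v:\T=\R/\Z\to\R$ analytic and $\alpha\in(0,1)$ irrational. The choice $v(x)=2\lambda\cos2\pi x$ gives the almost Mathieu operator. We write $\Sigma$ for the spectrum, $\mu_x^f$ for the spectral measure of $f$, and $\mu_x=\mu_x^{e_0}$. Let $p_n/q_n$ be the approximants of $\alpha$, and let
\[
\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}.
\]

For Diophantine $\alpha$, Avila and Jitomirskaya \cite{AJ} proved that
\begin{equation}\label{main}
\mu^f_x(X)\le C|X|^{1/2}\|f\|_{\ell^1}^2\qquad\text{for all }x\in\T,\ f\in\ell^1(\Z),
\end{equation}
when $X$ is an interval near an almost reducible energy. For the almost Mathieu operator with $|\lambda|<1$ this covers all intervals. The exponent $1/2$ cannot be improved. They asked whether $X$ can be any Borel set, and suggested that some exponential approximation of $\alpha$ by rationals could be allowed. Our first result says exactly how much.

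\begin{thm}\label{amo}
For the almost Mathieu operator with $0<|\lambda|<1$ and any irrational $\alpha$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\displaystyle\sum_n|\lambda|^{q_n}\Big(\frac{q_{n+1}}{q_n}\Big)^2<\infty$.
\item[(b)] There is $C$ such that $\mu_x(J)\le C|J|^{1/2}$ for all $x$ and all intervals $J$.
\item[(c)] There is $C$ such that \eqref{main} holds for all Borel sets $X$.
\end{enumerate}
\end{thm}

Thus the estimate holds if $|\lambda|<e^{-2\beta}$ and fails if $|\lambda|>e^{-2\beta}$. Both alternatives occur when $|\lambda|=e^{-2\beta}$: take $q_{n+1}\asymp|\lambda|^{-q_n/2}$, or $q_{n+1}\asymp q_n|\lambda|^{-q_n/2}$.

For a general potential, let $L(E,y)$ be the Lyapunov exponent of the cocycle
\[
A^{(E)}(z)=\begin{pmatrix}E-v(z)&-1\\1&0\end{pmatrix}
\]
over the rotation by $\alpha$ of the circle $\Im z=y$. For $E\in\Sigma$, let $h(E)$ be the supremum of those $h\ge0$ such that $v$ extends holomorphically to $|\Im z|<h$ and $L(E,y)=0$ for $|y|<h$. The energy is \emph{subcritical} if $h(E)>0$. Almost reducible energies in $\Sigma$ are subcritical. For the almost Mathieu operator with $|\lambda|<1$ one has $2\pi h(E)=-\ln|\lambda|$.

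\begin{thm}\label{gen}
Let $E_0\in\Sigma$ satisfy $\beta(\alpha)<\pi h(E_0)$. Then there are $C$ and a neighborhood of $E_0$ such that \eqref{main} holds for all Borel subsets $X$ of that neighborhood.
\end{thm}

\begin{rem}
If $v$ is holomorphic near $\{|\Im z|\le h\}$ and $h'<h$, then all energies in the spectrum of $H_{\lambda v,\alpha,x}$ have $h(E)\ge h'$ once $|\lambda|<\lambda_0(v,h,h')$ (see \S\ref{sub}). So for small potentials \eqref{main} holds for all Borel sets whenever $\beta<\pi h'$.
\end{rem}

Beyond the threshold, H\"older continuity can be lost altogether. Let $N=\int\mu_x\,dx$ be the density of states measure.

\begin{thm}\label{log}
\begin{enumerate}
\item Let $E_0\in\Sigma$ and $0<\pi h(E_0)\le\beta<\infty$. For every $t<\beta/(\beta-\pi h(E_0))$ we have $N(J)\le C\big|\ln|J|\big|^{-t}$ for all intervals $J$ in a neighborhood of $E_0$.
\item For the almost Mathieu operator with $e^{-2\beta}<|\lambda|<1$, this bound fails near $\max\Sigma$ for every $t>2\beta/(2\beta+\ln|\lambda|)$. (The quotient is $1$ if $\beta=\infty$.)
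\end{enumerate}
\end{thm}

By Aubry duality, the integrated density of states of the almost Mathieu operator with $|\lambda|\ne0,1$ is therefore $1/2$-H\"older if $\big|\ln|\lambda|\big|>2\beta$, and is not H\"older of any order if $\big|\ln|\lambda|\big|<2\beta$. We do not determine the optimal modulus of the individual measures $\mu_x$ beyond the threshold.

\subsection{Further perspective}

Liu and Yuan \cite{LY} extended the interval estimate of \cite{AJ} to small potentials analytic in a band of width $C\beta$, with $C$ a large absolute constant. Li, You and Zhou \cite{LYZ} described the local distribution of $\mu_x$ for Diophantine $\alpha$. Recently Wang and Zhou \cite{WZ} proved \eqref{main} for Borel sets when $\alpha$ is Diophantine and the whole spectrum is subcritical. Theorem \ref{gen} contains that result, and needs no hypothesis on the rest of the spectrum.

For the integrated density of states of the almost Mathieu operator, H\"older continuity for $\big|\ln|\lambda|\big|>4\beta$ follows from Han and Schlag \cite{HS}. Avila, Last, Shamis and Zhou \cite{ALSZ} showed that it fails for $\big|\ln|\lambda|\big|<2\beta/3$, where they exclude the logarithmic exponents $t>3$. The value $2\beta$ also appears in Liu's localization theorem for completely resonant phases \cite{Liu}.

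We bound the Lyapunov exponent in the gaps, convert this into an estimate on the geometry of $\Sigma$, and then use that $H_x$ is reflectionless. The last step follows \cite{WZ}, where the square of the Borel transform is expanded in partial fractions under a condition of Craig type \cite{Cr}. We sum the residues rather than their square roots, which is what allows us to reach condition (a).

Almost reducibility of subcritical cocycles is Avila's theorem \cite{A2,A3}. We need a version with subexponential conjugacies in almost the whole band, and prove it in Section \ref{dyn}. The use of invariant metrics there was suggested by \cite{IM}, and we claim no priority for Lemma \ref{ar}. The renormalization is in the spirit of \cite{AK}, and Lemma \ref{nonres} is a form of a lemma of Hou and You \cite{HY}.

\section{Preliminaries}

Let $\Omega_h=\{|\Im z|<h\}$, and let $\|F\|_h$ be the supremum of $\|F\|$ over $\Omega_h$ (over $\R$ if $h=0$). For a $1$-periodic matrix function put $|F|_h=\sum_{i,j,k}|\hat F_{ij}(k)|e^{2\pi h|k|}$. This norm is submultiplicative, and $|F|_h\le C\|F\|_{h'}$ for $h<h'$. Constants $C,c$ and the symbols $O(\cdot)$, $o(\cdot)$ are uniform in the energy and the phase; asymptotics refer to $n\to\infty$.

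\subsection{Cocycles}

For $A:\T\to\SL(2,\C)$, let $A_t$, $t\in\Z$, be the iterates over $x\mapsto x+\alpha$. A conjugacy $B$ replaces $A$ by $B(x+\alpha)A(x)B(x)^{-1}$. The function
\[
\Lambda_y(T)=\max_{|t|\le T}\ln\|A_t\|_y
\]
is nondecreasing and subadditive.

We identify $\SL(2,\R)$ with $\SU(1,1)$ by a unitary change of basis. Rotations become $R_\theta=\diag(e^{\pi i\theta},e^{-\pi i\theta})$, and we ignore overall signs. Functions with values in the Lie algebra are written
\[
g=\begin{pmatrix}it&w\\ \bar w&-it\end{pmatrix},\qquad t\text{ real}.
\]
Since $\|R_\theta e^{g}\|\le e^{|w|}$ on $\R$,
\begin{equation}\label{off}
L(\alpha,R_\theta e^g)\le\|w\|_0 .
\end{equation}

Let $\varrho\in\T$ be the projective fibered rotation number, so that $\varrho(R_\theta e^g)=\theta+O(\|g\|_0)$. A real conjugacy $B$ adds $m\alpha$ to $\varrho$, where $m$ is its degree; $R_{kx}$ has degree $k$. If $B$ is $1$-periodic and holomorphic in $\Omega_h$, then
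\begin{equation}\label{deg}
|m|\le C\ln(2\|B\|_h).
\end{equation}
Indeed, in real coordinates $\int\ln|(B_{11}+iB_{21})(x+iy)|\,dx$ is convex in $y$, and at $y=0$ it has slope $\pm\pi m$ and is at least $-\ln\|B\|_0$.

\subsection{Schr\"odinger operators}

The Lyapunov exponent satisfies the Thouless formula $L(z)=\int\ln|z-E|\,dN(E)$. Modulo $1$, $\varrho(A^{(E)})=\pm N(-\infty,E]$. On each gap of $\Sigma$ this equals $k\alpha$ for an integer $k$, the \emph{label} \cite{JM,DS}. We call the gap $G_k$. The two unbounded gaps have label $0$, and the other labels are distinct. The $N$-measure of the interval between $G_k$ and $G_l$ is at least $\|(k-l)\alpha\|_\T$. Put
\[
L_k=\sup_{G_k}L,\qquad\chi(k,l)=\frac{\min\{|G_k|,|G_l|\}}{\dist(G_k,G_l)}.
\]

\begin{lemma}\label{harnack}
If $G$ is an interval in a bounded gap, with midpoint $E$, then $|G|\le CL(E)$. If $k\neq l$ and $L_l\le\|(k-l)\alpha\|_\T/70$, then $\chi(k,l)\le70L_l/\|(k-l)\alpha\|_\T$.
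\end{lemma}

\begin{proof}
$L$ is nonnegative and harmonic off $\Sigma$. Let $R\ge|G|$. Harnack's inequality, first in the disk with diameter $G$ and then in the upper half-plane, gives $L(E+iR)\le12RL(E)/|G|$. The Thouless formula gives $L(E+iR)\ge\frac{\ln2}2N[E-R,E+R]$. Take $R$ a large constant for the first claim, and $G=G_l$, $R=|G_l|+\dist(G_k,G_l)$ for the second.
\end{proof}

By Kotani theory \cite{Si}, for almost every $x$ the boundary values of the Borel transform of $\mu_x$ are purely imaginary almost everywhere on $\{L=0\}$.

\subsection{Subcritical energies}\label{sub}

We use the following facts from \cite{A1,BJ}. The function $L(E,y)$ is continuous. In $y$ it is even, convex and piecewise linear, with slopes in $2\pi\Z$. If $E\in\Sigma$ and it is constant near $y=0$, then $L(E)=0$.

Call $(I,h_1)$ \emph{admissible} if $I$ is a compact interval, $v$ is holomorphic near $\overline\Omega_{h_1}$, and $L(E,y)=0$ for $E\in\Sigma\cap I$, $|y|\le h_1$. If $E\in\Sigma$, $h_1<h_2$ and $L(E,h_2)<2\pi(h_2-h_1)$, then $L(E,y)=0$ for $|y|\le h_1$. Hence for each $h_1<h(E_0)$ some neighborhood $I$ of $E_0$ is admissible. This also covers small potentials $\lambda v$, for which $L(E,h)\le C|\lambda|^{1/2}$ on $\Sigma$. By unique ergodicity and compactness, admissibility implies $\Lambda_{h_1}(T)=o(T)$ uniformly in $E\in\Sigma\cap I$.

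For the almost Mathieu operator with $\lambda\ne0$, $L(E,y)=\max\{0,\ln|\lambda|+2\pi|y|\}$ on $\Sigma$ \cite{A1}.

\subsection{Rational approximations}

Let $\delta_n=q_n\alpha-p_n$ and $d_n=|\delta_n|$. The $\delta_n$ alternate in sign, and
\begin{equation}\label{cf}
\frac1{2q_{n+1}}<d_n<\frac1{q_{n+1}},\qquad\|k\alpha\|_\T\ge d_n\quad\text{for }0<|k|<q_{n+1}.
\end{equation}
When $n$ is fixed we write $p,q,\delta,d$ for $p_n,q_n,\delta_n,d_n$.

\section{Estimates on the dynamics}\label{dyn}

No arithmetic condition on $\alpha$ is used in this section.

\subsection{Invariant metrics}

The Wiener--Masani theorem \cite{WM} states that an integrable positive definite matrix function on the circle, with integrable $\ln\det$, equals $B^*B$ almost everywhere for some $B\in H^2$ with $\det B$ outer. Recall that functions of the Smirnov class form an algebra, and that for them $\ln\|F\|$ is bounded by the Poisson integral of its boundary values.

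\begin{lemma}\label{wm}
Let $P$ be a measurable positive definite $2\times2$ matrix function on $\partial\Omega_h$, with $\det P=1$ and $\ln\|P(z)\|\le a(1+|\Re z|)$.
\begin{enumerate}
\item There is $B:\Omega_h\to\SL(2,\C)$ of Smirnov class with $B^*B=P$ almost everywhere on $\partial\Omega_h$. It satisfies $\ln\|B(z)\|\le Ca(1+|\Re z|)$ and $\|B\|_h^2\le\sup\|P\|$.
\item If $F:\Omega_h\to\SL(2,\C)$ is of Smirnov class and $\|F\|\le e^\eps$ on the boundary, $0\le\eps\le4$, then $\|F'\|_{h'}\le C\eps$ for $h'<h$. In particular, if $\eps=0$ then $F$ is a unitary constant, so $B$ is unique up to a unitary factor on the left.
\end{enumerate}
\end{lemma}

\begin{proof}
Map the strip to the disk, factor $P/\|P\|$, and multiply by the scalar outer function of modulus $\|P\|^{1/2}$. The determinant is then outer with unimodular boundary values, so it is constant and can be made $1$. The bounds follow from the Poisson integral. In (2) we have $\|F\|\le e^\eps$ throughout $\Omega_h$. So the harmonic function $F^{-1}-F^*$ has norm $\|F\|-\|F\|^{-1}\le C\eps$, and we apply the gradient estimate to its $\bar z$-derivative.
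\end{proof}

Below, cocycles are holomorphic near the closed band in question.

\begin{lemma}\label{ar}
Let $A$ be real on $\R$, with $\|A_t\|_h\le Ke^{\eps|t|}$ for all $t$, where $0<\eps<1$. Let $h'<h$. There are a real $1$-periodic conjugacy $B$ with $\|B\|_h\le CK\eps^{-1/2}$, and $\theta\in\R$, such that $\|B(\cdot+\alpha)AB^{-1}-R_\theta\|_{h'}\le C\eps$.
\end{lemma}

\begin{proof}
Work in real coordinates. Let $P_0=\sum_te^{-4\eps|t|}A_t^*A_t$ and $P=P_0/\sqrt{\det P_0}$. Then $\|P\|\le CK^2/\eps$ and $A(z)^*P(z+\alpha)A(z)\le e^{8\eps}P(z)$. Let $B$ be the factor of $P$, normalized so that $B(0)$ is positive definite.

Since $P(\bar z)=\overline{P(z)}$, uniqueness gives $\overline{B(\bar z)}=VB(z)$ with $V$ unitary. So $B(0)^*B(0)$ is real, hence $B(0)$ is real and $V=1$. Likewise $B(z+1)=e^{J}B(z)$ with $J$ real, antisymmetric and $\|J\|\le\pi$.

The function $F(z)=B(z+\alpha)A(z)B(z)^{-1}$ has norm at most $e^{4\eps}$ on the boundary. By Lemma \ref{wm}, it is $O(\eps)$-close to a constant rotation on $\Omega_{h'}\cap\{|\Re z|\le1\}$. The periodic conjugacy $e^{-zJ}B(z)$ has the required properties.
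\end{proof}

\subsection{Renormalization}

We will use Lemma \ref{ar} with $\eps=o(1/q_n)$ and $K=e^{o(q_n)}$. This requires more than $\Lambda_h(T)=o(T)$.

\begin{lemma}\label{ren}
Suppose $\Lambda_y(T)=o(T)$, and let $a=1+\Lambda_y(q_{n-1}q_n)$. There is $C_0$, depending only on an upper bound for $y$, such that for $0<\sigma<y$ and $T\geq 1$,
\[
C_0(a+\ln T)\le\sigma q_n\quad\Longrightarrow\quad\Lambda_{y-\sigma}(T)\le C_0(a+\ln T).
\]
\end{lemma}

\begin{proof}
Here put $q=q_{n-1}$, $Q=q_n$, $b=\delta_{n-1}$, $\delta=\delta_n$. For $z\in\partial\Omega_y$ with $j\le\Re z/b<j+1$, let $P(z)=A_{-jq}(z)^*A_{-jq}(z)$. Then $A_q(z)^*P(z+b)A_q(z)=P(z)$, and $\ln\|P(z)\|\le Ca(1+|\Re z|)$ by subadditivity and \eqref{cf}. Let $B$ be the factor of $P$. By Lemma \ref{wm}, $V=B(z+b)A_q(z)B(z)^{-1}$ is a unitary constant. We may assume that $V=\pm R_\theta$ with $|\theta|\le1/2$.

Let $M(z)=B(z+\delta)A_Q(z)B(z)^{-1}$. Computing $A_{Q+q}$ in two ways gives $M(z+b)=VM(z)V^{-1}$, so $\|M\|_y\le e^{Ca}$. The diagonal entries of $M$ are series in $e^{2\pi ijz/b}$, and the other two entries are series in $e^{\pm2\pi i(j+\theta)z/b}$. For $j\ne0$ these frequencies have modulus at least $Q/2$. Hence for $|s|\le y-\sigma$,
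\[
M(x+is)=R_{\theta x/b}M(is)R_{\theta x/b}^{-1}+O(e^{Ca-\pi\sigma Q}).
\]
So, up to unitary factors, $M_j(z)=M(z+(j-1)\delta)\cdots M(z)$ is a product of $j$ matrices that are $O(e^{Ca-\pi\sigma Q})$-close to $M_*=R_{\theta\delta/b}^{-1}M(is)$. Triangularize $M_*$ by a unitary matrix, and then conjugate by a diagonal matrix which divides the off-diagonal entry by $Te^{Ca}$. If $C_0$ is large, all factors become $\diag(\zeta,\zeta^{-1})+O(1/T)$, with $|\zeta|\ge1$.

Let $l=\lfloor j|\delta/b|\rfloor$ and $t_j=jQ+lq$. Then $|j\delta+lb|\le|b|$ and
\[
V^lM_j(z)=B(z+j\delta+lb)A_{t_j}(z)B(z)^{-1}.
\]
So $\ln\|M_j(z)\|=\ln\|A_{t_j}(z)\|+O(a)$ for $|\Re z|\le1$. If $|\zeta|>1+C/T$ with $C$ large, the factors would preserve and expand a cone, contradicting $\Lambda_y(t)=o(t)$. Therefore $\ln\|M_j\|\le C(a+\ln T)$ for $j\le T$. Finally, $0<t_{j+1}-t_j\le2Q$ and $\Lambda_y(2Q)\le2a$.
\end{proof}

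\begin{prop}\label{growth}
If $(I,h_1)$ is admissible and $h'<h_1$, then $\Lambda_{h'}(q_n^2)=o(q_n)$ uniformly in $E\in\Sigma\cap I$.
\end{prop}

\begin{proof}
Fix $y_0\in(h',h_1)$ and a large denominator $Q_0$. Let $Q_{j+1}$ be the first denominator that is at least $Q_j^2$. By Lemma \ref{ar} with $\eps=cQ_0^{-3}$, after a conjugacy bounded uniformly in $E$ we may assume $\Lambda_{y_0}(Q_0^4)\le Q_0$.

Suppose $\Lambda_{y_j}(Q_j^4)\le Q_j$. The denominator preceding $Q_{j+1}$ is less than $Q_j^2$. So Lemma \ref{ren} applies with $q_n=Q_{j+1}$, $a\le3Q_{j+1}/Q_j$, $T=Q_{j+1}^4$ and $\sigma=C/Q_j$. With $y_{j+1}=y_j-\sigma$ it gives
\[
\Lambda_{y_{j+1}}(Q_{j+1}^4)\le CQ_{j+1}/Q_j\le Q_{j+1}.
\]
If $Q_0$ is large, all $y_j$ exceed $h'$. A denominator $q\in[Q_j,Q_{j+1})$ has $q^2\le Q_j^4$, so $\Lambda_{h'}(q^2)\le Cq/Q_{j-1}$.
\end{proof}

\subsection{Resonances}

Call $g$ \emph{$(\theta,\kappa)$-resonant} if $\hat t(k)=0$ whenever $\|k\alpha\|_\T\ge\kappa$, and $\hat w(k)=0$ whenever $\|k\alpha-\theta\|_\T\ge\kappa$.

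\begin{lemma}\label{nonres}
Let $0<\kappa<1$ and $|f|_h\le c\kappa$. A conjugacy $e^Y$ with $|Y|_h\le C|f|_h/\kappa$ takes $R_\theta e^f$ to $R_\theta e^g$, where $g$ is $(\theta,\kappa)$-resonant. The map $f\mapsto g$ is $C$-Lipschitz for $|\cdot|_h$ and fixes $0$. The constants are absolute.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto the nonresonant modes. On its range, the operator $\mathcal LY=R_\theta^{-1}Y(\cdot+\alpha)R_\theta-Y$ has an inverse of norm at most $1/(4\kappa)$. With $Z=\mathcal LY$ we have $g=\Psi(Y,Z,f):=\log(e^{Y+Z}e^fe^{-Y})$.

The map $\Psi$ is analytic near $0$, has linear part $Z+f$, and vanishes when $Z=f=0$. So $\partial_Y\Psi=O(|Z|_h+|f|_h)$. For small $c$, it follows that $Z\mapsto Z-\Pi\Psi(\mathcal L^{-1}Z,Z,f)$ is a contraction of the ball $|Z|_h\le2c\kappa$ in the range of $\Pi$. Its fixed point is Lipschitz in $f$ and solves $\Pi g=0$.
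\end{proof}

\begin{prop}\label{nf}
Let $(I,h_1)$ be admissible, $h'<h_1$ and $\xi>0$. For large $n$ and $E_*\in\Sigma\cap I$ there are $\theta\in\R$ and an integer $m=o(q)$ with the following property. For every $E$ in the \emph{window} $|E-E_*|\le e^{-\xi q}$, a real conjugacy $B$ of degree $m$ with $|B|_{h'}\le e^{o(q)}$ takes $A^{(E)}$ to $R_\theta e^{g_E}$, where $g_E$ is $(\theta,\frac1{4q})$-resonant and
\[
|g_E|_{h'}=o(1/q),\qquad|g_E-g_{E_*}|_{h'}\le e^{o(q)}|E-E_*|.
\]
\end{prop}

\begin{proof}
By Proposition \ref{growth} and subadditivity, in a band larger than $\Omega_{h'}$ the cocycle $A^{(E_*)}$ satisfies the hypothesis of Lemma \ref{ar} with $K=e^{o(q)}$ and $q^{-2}\le\eps=o(1/q)$. Use the resulting conjugacy for the whole window, and then apply Lemma \ref{nonres}. The degree is bounded by \eqref{deg}.
\end{proof}

Let $k_0$ be an integer such that $\theta'=\theta-k_0\alpha$ is $O(1/q)$ modulo $1$, and take the small representative of $\theta'$. Conjugating by $R_{k_0x}^{-1}$ gives the cocycle
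\begin{equation}\label{F}
F=e^f,\qquad f=R_{k_0x}^{-1}\check fR_{k_0x},\qquad\check f=\log(R_{\theta'}e^{g_E}).
\end{equation}
Its rotation number is $\varrho(F)=\varrho(A^{(E)})-k_*\alpha$, where $k_*=k_0-m$. We will write $f=f_0+\tilde f$ with $f_0$ constant, and denote by $it_0$ and $\nu$ the entries in the first row of $f_0$.

\begin{lemma}\label{one}
Let $k_0$ be a solution of $\|k\alpha-\theta\|_\T<\frac1{4q}$ of least modulus. Let $y\ge0$ and $h''=h'-2y>0$. In the norm $|\cdot|_y$, the off-diagonal part of $g_E$ is at most $e^{-2\pi h''|k_0|}$, and its nonconstant diagonal part is at most $e^{-2\pi h''q}$. If $|k_0|\le q/2$, then $f=f_0+\tilde f$ with
\[
|\nu|\le e^{-2\pi h''|k_0|},\qquad|\tilde f|_y\le e^{-2\pi h''(q-|k_0|)}.
\]
\end{lemma}

\begin{proof}
By \eqref{cf}, distinct resonant modes of the same entry differ by at least $q$. So the nonzero modes of $t$ have $|k|\ge q$. The modes $k\ne k_0$ of $w$ have $|k|\ge\max\{|k_0|,q-|k_0|\}$, and hence $|k-k_0|\le2|k|$. Let $f_0$ be the matrix obtained from \eqref{F} by keeping only $\hat t(0)$ and $\hat w(k_0)$ in $g_E$.
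\end{proof}

\subsection{Cocycles near the identity}

Let $F=e^{f_0+\tilde f}$ be real, with $f_0$ constant and $f_0,\tilde f$ small in some norm $|\cdot|=|\cdot|_y$. For $0<\omega\le1$ put
\begin{equation}\label{s}
s(\omega)=|\tilde f|+\frac{|\tr f_0\tilde f|}{\max\{\omega,|\det f_0|^{1/2}\}}\le C|\tilde f|\Big(1+\frac{|\nu|}\omega\Big).
\end{equation}
The inequality holds because $\det f_0=t_0^2-|\nu|^2$.

\begin{lemma}\label{bal}
\begin{enumerate}
\item After a constant conjugacy of norm at most $C\omega^{-1/2}$, we have $|\tilde f|\le Cs(\omega)$, and in real coordinates $f_0$ is antisymmetric, symmetric, or of norm at most $\omega$.
\item Let $r=\|\varrho(F)\|_\T>0$. If $s(r)\le cr$, then a constant conjugacy takes $F$ to $R_\vartheta e^g$ with $|g|\le Cs(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a rotation, $f_0=\left(\begin{smallmatrix}0&b\\b'&0\end{smallmatrix}\right)$ in real coordinates, with $|b|\ge|b'|$. Let $\omega'=\max\{\omega,|bb'|^{1/2}\}$. If $|b|\le\omega'$ there is nothing to do. Otherwise conjugate by a diagonal matrix so that $|b|$ becomes $\omega'$. The only entry of $\tilde f$ that grows is $\tilde f_{21}$, which is multiplied by $|b|/\omega'$. Now (1) follows from
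\begin{equation}\label{tr}
b\tilde f_{21}=\tr f_0\tilde f-b'\tilde f_{12},\qquad|b'|\le\omega'.
\end{equation}

For (2), take $\omega=c_1r$ with $c_1$ small, and $c\le c_1^2$. If $f_0$ were symmetric or of norm at most $\omega$, then either $F$ would preserve a cone, or $F=1+O(c_1r)$. Both contradict $\|\varrho(F)\|_\T=r$. So $e^{f_0}$ is a rotation.
\end{proof}

\section{Regularity of the spectral measures at subcritical energies}

\subsection{Spectral measures and gaps}

Here the labels range over the gaps meeting the interior of $I$.

\begin{thm}\label{crit}
Let $I$ be a compact interval with $L=0$ on $\Sigma\cap I$. Suppose that
\begin{equation}\label{cond}
\lim_{K\to\infty}\ \sup_k\sum_{|l|\ge K,\ l\ne k}\chi(k,l)=0.
\end{equation}
Then for each compact interval $I'\subset\operatorname{int}I$, \eqref{main} holds for all Borel sets $X\subset I'$.
\end{thm}

\begin{proof}
List the components $J_j=(a_j,b_j)$ of $\operatorname{int}I\setminus\Sigma$ by decreasing length. Let $D_{ij}=\dist(J_i,J_j)$, which is positive for $i\ne j$ since $\Sigma$ has no isolated points. By \eqref{cond}, the numbers $\sigma_M=\sup_i\sum_{j>\max\{i,M\}}|J_j|/D_{ij}$ are finite and tend to $0$. Define
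\[
K_j=|J_j|\max_{e\in\partial J_j}\prod_{i<j}\Big(1+\frac{|J_i|}{\dist(e,J_i)}\Big).
\]

We first show that $\sum K_j<\infty$. For $i<j$, let $e_i$ and $e_i'$ be the endpoints of $J_i$ nearer to and farther from $J_j$. The product above is the value at $e$ of $\prod_{i<j}(z-e_i')/(z-e_i)$. This function equals $1$ at infinity, and its residue at $e_i$ has modulus at most $e^{\sigma_0}K_i$. Hence
\[
K_j\le|J_j|+e^{\sigma_0}\sum_{i<j}K_i\frac{|J_j|}{D_{ij}}.
\]
Choose $M$ with $e^{\sigma_0}\sigma_M\le1/2$. Summing over $M<j\le M'$ gives $\sum_{M<j\le M'}K_j\le|I|+\frac12\sum_{i\le M'}K_i$, which proves the claim.

Let $x$ be typical in the sense of Kotani theory, and let $\mathcal G$ be the Borel transform of $\mu_x$. If $\Sigma\cup I\subset[-R,R]$, then
\[
\mathcal G(z)=\frac1{R-z}\exp\int_{-R}^R\frac{\xi(E)\,dE}{E-z},\qquad\xi(E)=\frac1\pi\arg\mathcal G(E+i0).
\]
We have $\xi=1/2$ almost everywhere on $\Sigma\cap I$. Since $\mathcal G$ increases on $J_j$, there is $c_j\in[a_j,b_j]$ with $\xi=1$ on $(a_j,c_j)$ and $\xi=0$ on $(c_j,b_j)$.

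Replace $\xi$ by $1/2$ on all $J_j$ with $j>M$. This gives Borel transforms $\mathcal G_M$ of probability measures $\mu^{(M)}$, which converge weakly to $\mu_x$. In a fixed complex neighborhood of $I'$,
\[
|\mathcal G_M|^2\le C|\Pi_M|,\qquad\Pi_M(z)=\prod_{j\le M}\frac{(z-c_j)^2}{(z-a_j)(z-b_j)},
\]
with $C$ independent of $x$ and $M$. So near $I'$ the measure $\mu^{(M)}$ is absolutely continuous, with density at most $C|\Pi_M|^{1/2}$.

The poles of $\Pi_M$ are simple, and the residues at $a_j$ and $b_j$ are real and of modulus at most $e^{\sigma_0}K_j$. Boole's identity says that $|\{E:|\sum r_i/(E-e_i)|>t\}|=2t^{-1}\sum r_i$ when all $r_i>0$. Treating the two signs separately, we get $|\{|\Pi_M-1|>t\}|\le Ct^{-1}\sum K_j$. Therefore $\mu^{(M)}(U)\le C|U|^{1/2}$ for open sets $U$ near $I'$.

This inequality passes to weak limits. So it holds for $\mu_x$, first for almost every $x$ and then for every $x$. By outer regularity it holds for Borel sets. Finally, as in \cite{AJ}, $\mu_x^f(X)^{1/2}\le\sum_k|f(k)|\,\mu_{x+k\alpha}(X)^{1/2}$.
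\end{proof}

\subsection{Proof of Theorem \ref{gen}}

Let $\Xi_n(k)$ be the sum of $\chi(k,l)$ over those $l\ne k$ for which
\[
q_n/2\le\max\{|k|,|l|\}<q_{n+1}/2.
\]
The sum in \eqref{cond} is at most $\sum_{q_{n+1}>2K}\Xi_n(k)$. By \eqref{cf}, for $|k|<q_{n+1}/2$,
\begin{equation}\label{harm}
\sum_{l\ne k,\ |l|<q_{n+1}/2}\|(k-l)\alpha\|_\T^{-1}\le Cd_n^{-1}\ln q_{n+1}.
\end{equation}
Theorem \ref{gen} follows from Theorem \ref{crit} and the next proposition, applied with $\beta/\pi<h'<h_1<h(E_0)$.

\begin{prop}\label{easy}
Let $(I,h_1)$ be admissible and $0<h'<h_1$. Then $\sup_k\Xi_n(k)\le e^{-cq_n}$ for all large $n$ such that $d_n\ge e^{-\pi h'q_n}$.
\end{prop}

\begin{proof}
Fix $h'<h''<h_2<h_1$. By Lemma \ref{harnack} and \eqref{harm}, it is enough to show that $L_l\le e^{-\pi h''q}$ when $q/2\le|l|<q_{n+1}/2$.

Let $E_*\in I$ be an endpoint of $G_l$. Apply Proposition \ref{nf} in the band $\Omega_{h_2}$, with $\xi=\pi h'$. Let $E\in G_l$ lie in the window, and take $k_0$ as in Lemma \ref{one}, with $y=0$.

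If $2h_2|k_0|\ge h''q$, then $L(E)\le e^{-\pi h''q}$ by \eqref{off}. Otherwise $|k_*|<q/2$, so $0<|l-k_*|<q_{n+1}$ and $r=\|\varrho(F)\|_\T\ge d$. By \eqref{s} and Lemma \ref{one},
\[
s(r)\le C\big(e^{-\pi h_2q}+d^{-1}e^{-2\pi h_2q}\big)\le Ce^{-\pi h_2q}=o(d).
\]
So Lemma \ref{bal} gives $L(E)\le Ce^{-\pi h_2q}\le e^{-\pi h''q}$.

By Lemma \ref{harnack}, the part of $G_l$ in the window has length at most $Ce^{-\pi h''q}$. This is less than the radius of the window, so that part is all of $G_l$.
\end{proof}

\section{The almost Mathieu operator}

A shift of the phase reduces matters to $0<\lambda<1$. Put $2\pi h=-\ln\lambda$, so that $([-5,5],h)$ is admissible. At scale $n$ we write
\[
\eps=\lambda^q=e^{-2\pi hq},\qquad S=S_n=\eps^{1/2}q_{n+1}/q_n.
\]
Condition (a) reads $\sum S_n^2<\infty$. Since (c) implies (b), we must show that (a) implies (c) and that (b) implies (a).

\subsection{Exponential scales}\label{exp}

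Call $n$ \emph{exponential} if $d<\eps^{1/3}$. For large exponential $n$,
\begin{equation}\label{sep}
\|k\alpha\|_\T\ge(1-o(1))/q\qquad\text{if }|k|\le2q^3,\ k\notin q\Z.
\end{equation}
Apply Proposition \ref{nf} in the band $\Omega_{0.995h}$, with the window $|E-E_*|\le\eps^{0.1}$. Let $h'=0.99h$. Choose $k_0$ with $|k_0|\le q$ and $\|\theta-k_0p/q\|_\T\le1/(2q)$, and define $F=e^f$ by \eqref{F}. From now on $f_0$ is the mean of $f$, and $t,w$ are the entries of $f$. We have
\begin{equation}\label{small}
|\theta'|,\ \|\varrho(F)\|_\T\le\frac{1+o(1)}{2q},\qquad|\hat t(k)|\le\eps^{0.99|k|/q},\qquad|\hat w(k)|\le\eps^{0.99|k+k_0|/q},
\end{equation}
the last two because $|\check f|_{h'}\le1$.

Let $g^\circ$ be the truncation of $g_E$ to the modes $|k|\le q^3$, and let $f^\circ$ be obtained from it by \eqref{F}. By \eqref{sep}, the diagonal modes of $g^\circ$ lie in $q\Z$, and those of its upper right entry lie in $k_0+q\Z$. So $f^\circ$ is $1/q$-periodic. Also $|g_E-g^\circ|_{h'}+|f-f^\circ|_{1/q}\le e^{-cq^3}$, an error which is negligible in all that follows.

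\begin{lemma}\label{det}
There are $a\asymp1$ and $x_0$ such that, in the norm $|\cdot|_{1/q}$,
\[
\det f=\mathrm{const}+\eps q^{-2}\big(a\cos2\pi q(x-x_0)+o(1)\big).
\]
\end{lemma}

\begin{proof}
Let $\tilde A=R_\theta e^{g_E}$. Then $A_q(z)=B(z+\delta)^{-1}\tilde A_q(z)B(z)$, so $\tr A_q=\tr\tilde A_q+O(de^{o(q)})$ on $\Omega_{h'}$.

In the product $\tilde A_q$, replace $\alpha$ by $p/q$, $g_E$ by $g^\circ$, and $\theta$ by $\theta'+k_0p/q$. The factors have norm $1+o(1/q)$ on $\Omega_{h'}$, so the error is $O(\eps^{1/4})$. The new product is $\pm R_{k_0z}e^{qf^\circ(z)}R_{k_0z}^{-1}$. Therefore
\[
\Theta:=2\cos\sqrt{q^2\det f^\circ}=\pm\tr A_q+O(\eps^{1/4})\quad\text{on }\Omega_{h'}.
\]
Now $\Theta$ is $1/q$-periodic, while $\tr A_q$ is a trigonometric polynomial of degree $q$ whose extreme coefficients have modulus $\eps$. Comparing Fourier coefficients gives $\Theta=\mathrm{const}+\eps(2\cos2\pi q(x-x_1)+o(1))$ in $|\cdot|_{1/q}$, for some $x_1$.

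In the same norm, $q^2\det f^\circ=(\pi q\theta')^2+o(1)$. The entire function $2\cos\sqrt u$ has no critical point on $[0,\pi^2/4]$, so we can apply its local inverse.
\end{proof}

Since $\tr f_0\tilde f=\det f_0+\det\tilde f-\det f$ has mean zero, it follows that
\begin{equation}\label{osc}
\tr f_0\tilde f=-\eps q^{-2}\big(a\cos2\pi q(x-x_0)+o(1)\big)+O(|\tilde f|_{1/q}^2).
\end{equation}

\subsection{Sufficiency}

Assume (a), and let $n$ be large and exponential. Then $S\to0$, $d\ge\eps^{1/2}/q$ and $\eps q^{-2}\le4S^2d^2$. Put $\varsigma=\varsigma_n=S+\eps^{0.02}$, so that $\sum\varsigma_n^2<\infty$.

\begin{prop}\label{fine}
For each $E_*\in\Sigma$ there is $k_*$, with $|k_*|\le0.6q$, such that the following holds for $E\in G_l$ in the window, $|l|<q_{n+1}/2$. If $l\ne k_*$, then
\[
L(E)\le C\varsigma^jd\,e^{-|l|/2q}+Ce^{-q^2},
\]
where $j=2$ if $|l|\le q^2$ and $\dist(l,q\Z)\le q/4$, and $j=1$ otherwise. If $l=k_*$ and $|l|\ge q/2$, then $L(E)\le C\eps^{0.44}$.
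\end{prop}

\begin{proof}
We use the norm $|\cdot|=|\cdot|_{1/q}$. Start with $|k_0|\le q/2$, and recall that $k_*=k_0+o(q)$. Let $r=\|\varrho(F)\|_\T=\|(l-k_*)\alpha\|_\T$. For $l\ne k_*$, writing $\alpha=p/q+\delta/q$ gives
\begin{equation}\label{r}
r\ge\max\{d,\ d|l-k_*|/2q\}.
\end{equation}
If $|l|\le q^2$, then $l\equiv k_*$ modulo $q$, by \eqref{sep} and \eqref{small}. So the values of $l$ with $j=2$ occur only in the first of the two cases below. The possibility $l=k_*$, $|l|\ge q/2$ occurs only in the second.

\emph{Case 1: $|k_0|\le0.45q$.} By \eqref{small},
\begin{equation}\label{case1}
|\tilde f|\le C\eps^{0.5445}.
\end{equation}
This is at most $\varsigma^2d$. By \eqref{osc} and \eqref{r}, $s(r)\le C\varsigma^2d$ for $l\neq k_*$.

\emph{Case 2: $|k_0|>0.45q$.} Let $k_0'=k_0-q\operatorname{sgn}k_0$, $\nu=\hat w(0)$ and $\nu'=\hat w(k_0'-k_0)$. Up to the phase $R_{k_0x}$, these are the modes $k_0$ and $k_0'$ of $\check f$. By \eqref{small},
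\[
|\nu|,|\nu'|\le\eps^{0.4455},\qquad|\tilde f|\le C|\nu'|+C\eps^{0.99}.
\]
With \eqref{off}, this proves the last assertion of the proposition.

If $|\nu'|>|\nu|$ at $E_*$, exchange the roles of $k_0$ and $k_0'$. This changes $\check f$ by $O(d)$ in $|\cdot|_{h'}$. Moving $E$ in the window changes $\check f$ by at most $\eps^{0.1-o(1)}$ in that norm. So with one choice of $k_0$, throughout the window,
\begin{equation}\label{nu}
|\nu'|\le|\nu|+C(d+\eps^{0.1-o(1)})\eps^{0.4455}\le|\nu|+\varsigma d.
\end{equation}

Let $l\ne k_*$. If $r\ge\eps^{0.1}$, then $s(r)\le C\eps^{0.44}$ by \eqref{s}. If $r<\eps^{0.1}$, then $|t_0|\le C(r+|\nu|+|\tilde f|)\le C\eps^{0.1}$. By \eqref{small}, the Fourier coefficient of $\det f=t^2-|w|^2$ at $k_0'-k_0$ is then $-\nu'\bar\nu+O(\eps^{1.09})$. Lemma \ref{det} gives $|\nu\nu'|\le C\varsigma^2d^2$, and \eqref{nu} gives $|\nu'|\le C\varsigma d$. Hence $|\tilde f|\le C\varsigma d$, and $s(r)\le C\varsigma d$ by \eqref{osc}.

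\emph{Conclusion.} For $l\ne k_*$ we have $s(r)=o(r)$ in all cases. By Lemma \ref{bal}, $F$ is conjugate to $R_\vartheta e^g$ with $|g|\le Cs(r)$ and $\|\vartheta\|_\T=(1+o(1))r$. By Lemma \ref{nonres}, we may assume that $g$ is $(\vartheta,r/10)$-resonant.

Each off-diagonal mode $k$ of $g$ then satisfies $0.8r\le\|k\alpha\|_\T\le1.2r$. By \eqref{sep} and \eqref{small}, either $|k|>q^3$, or $k\in q\Z$ and $|k|\ge0.8qr/d$. So \eqref{off} gives
\[
L(E)\le Cs(r)\big(e^{-r/d}+e^{-q^2}\big).
\]
Now use \eqref{r}, and note that $r/d\ge q^2$ when $r\ge\eps^{0.1}$.
\end{proof}

\begin{proof}[Proof that (a) implies (c)]
We check \eqref{cond} for $I=[-5,5]$. If $n$ is not exponential, Proposition \ref{easy} applies with $h'=2h/3$. For exponential $n$ we claim that
\begin{equation}\label{Xi}
\Xi_n(k)\le e^{-cq}+\begin{cases}C\varsigma^2&\text{if }|k|\le q/4,\\ C\varsigma&\text{otherwise.}\end{cases}
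\end{equation}
This suffices. Indeed $\Xi_n(k)=0$ unless $q_{n+1}>2|k|$, and at most three such $n$ have $q_n<4|k|$.

Consider a pair $k,l$ contributing to $\Xi_n(k)$. Let $l_+$ be the one of larger modulus and $l_-$ the other. Apply Proposition \ref{fine} at an endpoint $E_*$ of $G_{l_+}$. It gives $L\le C\eps^{1/3}$ on the part of $G_{l_+}$ in the window. By Lemma \ref{harnack}, the whole gap lies in the window and has length at most $C\eps^{1/3}$. We bound $\chi(k,l)$ by Lemma \ref{harnack} in each of the following cases.

The pairs with $|l_+|>q^2$ contribute at most $Ce^{-q/2}\ln q_{n+1}\le e^{-cq}$, by \eqref{harm}.

The pairs with $|l_+|\le q^2$ and $k\not\equiv l$ modulo $q$ contribute at most $Cq^3\eps^{1/3}$, by \eqref{sep}.

If $|l_+|\le q^2$, $k\equiv l$ and $l_+\ne k_*$, then $\chi(k,l)\le C\varsigma^je^{-|l|/2q}+e^{-q}$, with $j=2$ when $|k|\le q/4$. The sum over $l\equiv k$ satisfies \eqref{Xi}.

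The remaining possibility is $k\equiv l$ and $l_+=k_*$. Then $l_-=l_+-q\operatorname{sgn}l_+$, so $|k|\ge0.4q$, and there is at most one such $l$. If the two gaps are at distance at least $\eps^{0.1}/3$, then $\chi(k,l)\le C\eps^{0.2}$. Otherwise $G_{l_-}$ meets the middle half of the window. Since $l_-\ne k_*$, we have $L\le C\varsigma d$ on its part in the window, and as before this part is the whole gap. So $\chi(k,l)\le C\varsigma$.
\end{proof}

\subsection{Necessity}

Let $E_+=\max\Sigma$. The dual operator
\[
(\hat H_\theta\phi)_k=\lambda(\phi_{k+1}+\phi_{k-1})+2\cos2\pi(\theta+k\alpha)\,\phi_k
\]
has spectrum $\Sigma$ for every $\theta$, and Lyapunov exponent $-\ln\lambda$ on $\Sigma$.

\begin{lemma}\label{ground}
If (b) holds, then $\hat H_0\phi=E_+\phi$ has an even solution $\phi\in\ell^1(\Z)$ with $0<\phi_k\le\phi_0=1$.
\end{lemma}

\begin{proof}
For $0<r<1$ let $E=E_++r$ and $g_r(x)=\int(E-E')^{-1}d\mu_x(E')$. By (b), $c\le g_r\le Cr^{-1/2}$. Let $u^\pm$ be the positive solutions of $H_xu=Eu$ that decay at $\pm\infty$, with $u_0^\pm=1$. Then
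\[
g_r(x+j\alpha)=g_r(x)u_j^+u_j^-,\qquad|u_1^+-u_1^-|=|u_{-1}^+-u_{-1}^-|=1/g_r(x).
\]
Comparing geometric and arithmetic means, we see that $\psi_r=r^{1/4}g_r^{1/2}$ satisfies
\[
\psi_r(x+\alpha)+\psi_r(x-\alpha)+v(x)\psi_r(x)=E_+\psi_r(x)+O(r^{1/4}),\qquad0\le\psi_r\le C.
\]

The function $L(E_++\zeta^2)$ is positive and harmonic for $\Re\zeta>0$, so $L(E_++r)\ge cr^{1/2}$ by Harnack's inequality. Since $L(E_+)=0$ and $\int g_r\,dx=L'(E_++r)$, we have $\int\psi_r^2\ge c$, and hence $\int\psi_r\ge c$, along a sequence $r\to0$. A weak-$*$ limit is a bounded nonnegative solution $\psi\ne0$ at energy $E_+$.

Let $\phi_k=\hat\psi(k)/\hat\psi(0)$. Then $|\phi_k|\le1$, and $\phi$ is an $\ell^2$ eigenvector of $\hat H_0$ at the top of its spectrum. By the Perron--Frobenius argument it is positive, and by simplicity it is even. The Fej\'er means of $\psi$ at $0$ are bounded by $\|\psi\|_\infty$, so $\sum\phi_k<\infty$.
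\end{proof}

The sum of $S_n^2$ over the nonexponential $n$ always converges. So the next lemma shows that (b) implies (a), and completes the proof of Theorem \ref{amo}.

\begin{lemma}
For $\phi$ as in Lemma \ref{ground} and large exponential $n$, we have $\phi_q\ge c\min\{1,S^2\}$.
\end{lemma}

\begin{proof}
Let $U(\theta)$ and $W(\theta)$ be the determinants of $E_+-\hat H_\theta$ restricted to $[1,q-1]$ and to $[1-q,q-1]$. All such finite determinants are positive. They are the entries, up to constant factors, of products of the matrices $\left(\begin{smallmatrix}E_+-2\cos2\pi\theta&-\lambda^2\\1&0\end{smallmatrix}\right)$, whose Lyapunov exponent is zero. So on intervals of length at most $2q$ they are bounded by $e^{o(q)}$. By Bernstein's inequality, so are their derivatives of any fixed order.

By reflection, $W$ is even, and the determinant on $[1-q,-1]$ is $U(\theta-\delta)=U(-\theta)$. Apply Cramer's rule to $\phi$ on the intervals $[1-q,q-1]$ and $[1,2q-1]$. It gives
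\begin{equation}\label{cramer}
W(0)=2\eps U(0)\phi_q,\qquad W(\delta)\phi_q=\eps\big(U(\delta)+U(0)\phi_{2q}\big)\ge\eps U(\delta).
\end{equation}

We claim that $U(0)\ge e^{-o(q)}$. The trigonometric polynomial $U$ has degree $q-1$ and unimodular leading coefficient, so $\int U\ge\exp\int\ln U\ge1$. Its average over the points $-jp/q$, $0\le j<q$, equals $\int U$. Hence $U(-j\alpha)\ge1/2$ for some such $j$.

Let $u$ solve $\hat H_0u=E_+u$ with $u_0=0$ and $u_1=1$. It is odd, and $0<u_i\le\lambda^{-i}e^{o(q)}$ for $1\le i\le q+1$. The solution $\phi_ju+u_j\phi$ takes the values $0$ and $1$ at $-j$ and $1-j$. So its value at $q-j$ is $\lambda^{1-q}U(-j\alpha)$. Since $\phi\le1$, we get $u_i\ge\lambda^{1-q}/4$ for $i=j$ or for $i=q-j$, and this forces $q-i=o(q)$. Positivity and the equation give $u_{k+1}\ge cu_k$ for $k\ge1$. Thus $U(0)=\lambda^{q-1}u_q\ge e^{-o(q)}$, as claimed.

Replacing $\alpha$ by $p/q$ changes the determinants by $O(de^{o(q)})$. For frequency $p/q$, the determinant of length $2q-1$ is the one of length $q-1$ times the trace over a period. By Chambers' formula, that trace is $\tau(\theta)=\tau_0-2\cos2\pi q\theta$. Hence
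\[
W=U\tau+O(de^{o(q)})\quad\text{in }C^2(\T).
\]
By \eqref{cramer} and the claim, $\tau(0)=O(e^{-cq})$. So $W''(0)=(8\pi^2+o(1))q^2U(0)$. Since $W'(0)=0$, Taylor's formula gives
\[
W(\delta)=U(0)\big(2\eps\phi_q+(4\pi^2+o(1))q^2d^2\big),\qquad U(\delta)=(1+o(1))U(0).
\]
As $q^2d^2\le\eps S^{-2}$, \eqref{cramer} yields $2\phi_q^2+CS^{-2}\phi_q\ge1-o(1)$.
\end{proof}

\section{Beyond the threshold}

\subsection{Proof of Theorem \ref{log}(1)}

Fix $\gamma<1$ with $\gamma>1-\pi h(E_0)/\beta$. Choose $h''<h'<h_1<h(E_0)$ so that $\omega_n=e^{-\pi h''q_n}\le q_{n+1}^{\gamma-1}$ for large $n$. Let $y=(h'-h'')/2$, let $(I,h_1)$ be admissible, and let $E\in\Sigma\cap I$. We claim that for large $n$ and all $T$,
\begin{equation}\label{rate}
\Lambda_y(T)\le C(q_n+\omega_nT).
\end{equation}
Use Proposition \ref{nf} with $E_*=E$, and Lemma \ref{one}. If $|k_0|>q/2$, the cocycle $R_\theta e^{g_E}$ is $O(\omega_n)$-close to a constant rotation on $\Omega_y$. Otherwise $s(\omega_n)\le C\omega_n$ by \eqref{s}, and we apply Lemma \ref{bal}(1). In its symmetric case, $L(E)=0$ forces $f_0=O(\omega_n)$. So again the cocycle is $O(\omega_n)$-close to a rotation. All the conjugacies have norm at most $e^{Cq}$, which proves \eqref{rate}.

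Given a large $T$, choose $n$ with $q_n\le T^\gamma<q_{n+1}$. If $T\le q_{n+1}$ or $T\le1/\omega_n$, then \eqref{rate} gives $\Lambda_0(T)\le CT^\gamma$. Otherwise $q_n\le C\ln T\le C\ln q_{n+1}$, and \eqref{rate} gives $\Lambda_y(q_nq_{n+1})\le Cq_{n+1}^\gamma\ln q_{n+1}$. We then apply Lemma \ref{ren} at scale $n+1$, with $\sigma=y/2$. In all cases $\Lambda_0(T)\le CT^\gamma\ln T$.

Let $\ln(1/r)=C'T^\gamma\ln T$ with $C'$ large. Perturbing the products of length $T$ gives $L(E+ir)\le CT^{\gamma-1}\ln T$. By the Thouless formula,
\[
N(E-r^2,E+r^2)\le\frac{L(E+ir)}{\ln(1/r)}\le\frac CT.
\]
This is the required bound for every $t<1/\gamma$. \qed

\subsection{Proof of Theorem \ref{log}(2)}

We first note that for $0<r<1/2$ and $E\in\Sigma$,
\begin{equation}\label{avg}
\int\ln\|A_T^{(E)}(x)\|\,dx\le TL(E+ir)+C|\ln r|.
\end{equation}
Indeed, the entries of $A_T^{(E)}$ are polynomials in $E$ with real zeros, so their moduli do not decrease when $E$ is replaced by $E+ir$. Let $u^\pm$ be the solutions at $E+ir$ that decay at $\pm\infty$. The ratios $u^\pm_{j+1}/u^\pm_j$ have moduli at most $C/r$, and their imaginary parts have opposite signs and moduli at least $cr$. The quantities $u_T^+/u_0^+$ and $u_0^-/u_T^-$ are entries of half-line resolvents, so they are bounded by $1/r$. Hence $\|A_T^{(E+ir)}\|\le r^{-C}|u_T^-/u_0^-|$, and integrating the logarithm gives \eqref{avg}.

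Now take $n\to\infty$ along a sequence on which $q_n^{-1}\ln q_{n+1}\to\beta>\pi h$. These scales are exponential. Let $\omega=\eps^{1/2}/q$, so that $\omega/d\asymp S\to\infty$. Use \S\ref{exp} with $E=E_*=E_+$ and $|k_0|\le q/2$. Since $\varrho(A^{(E_+)})=0$, \eqref{sep} and \eqref{small} force $k_*=0$. So $\varrho(F)=0$ and $k_0=o(q)$.

The bound \eqref{case1} uses only \eqref{small}, so $|\tilde f|_{1/q}=o(\omega)$. Then \eqref{osc} gives $s(\omega)\le C\omega$. By Lemma \ref{bal}(1) we have $|\det f_0|\le C\omega^2$, for otherwise $\varrho(F)\ne0$ or $L(E_+)>0$. In the notation of the proof of that lemma, \eqref{osc} shows that $|b|/\omega\to\infty$. Rescale $b$ to $\omega$, using also a reflection if $b<0$. By \eqref{tr}, this gives
\[
f=\omega\begin{pmatrix}0&1\\V(qx)&0\end{pmatrix}+o(\omega),\qquad V(\vartheta)=V_0-a\cos2\pi(\vartheta-qx_0),\qquad|V_0|\le C.
\]
At each step of the dynamics, $\vartheta=qx$ moves by $\delta$.

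Suppose $V_0\le-a/4$. Then $V\le-a/4$ on half of the circle. During each passage through that half, every direction makes at least $c\omega/d\to\infty$ clockwise turns. The vertical direction can only be crossed clockwise. So the lifted rotation number is nonzero and $O(\omega)$, contradicting $\varrho(F)=0$.

Therefore $V\ge a/4$ on a third of the circle. There $F$ preserves the positive quadrant and expands the sum of the coordinates by a factor at least $1+c\omega$. The conjugacies used have norm at most $e^{Cq}$. With $T=\lfloor1/(10d)\rfloor$ we obtain
\[
\int\ln\|A_T^{(E_+)}(x)\|\,dx\ge cS-Cq.
\]

Suppose that $N(J)\le C\big|\ln|J|\big|^{-t}$ near $E_+$, with $t>1$. The Thouless formula then gives $L(E_++ir)\le C|\ln r|^{1-t}$. Taking $|\ln r|=T^{1/t}$ in \eqref{avg}, we find $S\le C(q+q_{n+1}^{1/t})$. Since $\ln S/\ln q_{n+1}\to1-\pi h/\beta$, this forces $t\le\beta/(\beta-\pi h)=2\beta/(2\beta+\ln\lambda)$. \qed

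\end{document}
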